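\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\hi}{{\hat\imath}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bo}{\mathbf{0}}

\begin{document}

\title{\textbf{Box factors of commuting actions as towers of compact group extensions, and applications}}
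\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe Host's box factor of any number $d$ of commuting actions of countable groups, with no ergodicity assumption and without extending the system. It is a tower of $d-1$ compact group extensions of the join of the isotropy factors, and this height is optimal. For $d\geq3$ it is a twisted Abelian extension of the join of the lower box factors, and a cocycle equation characterizes the extensions that occur. We give two applications: to the joint distribution of any number of isotropy factors, and to the minimal characteristic factors of nonconventional averages for any number of commuting transformations. Austin treated three isotropy factors and two transformations, and asked about the general case. In both applications we determine exactly which systems arise.
\end{abstract}

\tableofcontents

\section{Introduction}

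We consider finitely many countable groups $\G_i$ with commuting probability-preserving actions on a standard Borel probability space $(X,\cX,\mu)$. Commuting transformations, and subgroups of a given $\bbZ^n$-action, are the main examples. For a set $e$ of indices let $\G_e:=\prod_{i\in e}\G_i$, and let $\cI_e$ be the \textbf{isotropy factor} of $\G_e$-invariant sets. We abbreviate $\cI_{\{i\}}$ to $\cI_i$ and $\cI_{\{i,j\}}$ to $\cI_{ij}$, and put $[d]:=\{1,\ldots,d\}$.

Two isotropy factors are always relatively independent over their intersection. For three commuting transformations, Austin \cite[Theorem 1.1]{Aus} showed that the dependence among $\cI_1,\cI_2,\cI_3$ is confined to one compact group extension of each $\cI_{ij}\vee\cI_{ik}$. One of the transformations acts on its fibres from the left and another from the right. Building on Conze and Lesigne \cite{CL}, he gave a similar description of the characteristic factors for the averages
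\begin{equation}\label{eq:av}
\frac1N\sum_{n=1}^N\prod_{i=1}^d f_i\circ T_i^n
\end{equation}
when $d=2$ \cite[Theorem 1.2]{Aus}. Section 8 of his paper asks for both descriptions with more transformations.

Later work on general commuting tuples has mostly proceeded by enlarging the system. Examples are Austin's pleasant extensions \cite{AusConv,AusPl}, Host's magic extensions \cite{Host} and Leng's structured extensions \cite{Leng}; see also Cabezas, Donoso and Maass \cite{CDM} for minimal distal systems. Inside the given system, the characteristic factors are understood for powers of one transformation, by Host and Kra \cite{HK} and Ziegler \cite{Zie}, and under ergodicity assumptions \cite{FK}. In general Host \cite{Host} showed that the averages are controlled by certain `box factors', but he did not carry the Host--Kra structure theory over to them. Kuca's 2026 survey \cite[Example 1.8]{Kuca} still reports that these factors do not seem to have a good description inside the system. We give such a description, and use it to extend Austin's two theorems to all $d$.

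We need two definitions. A $\G_{[d]}$-system is a \textbf{box system} if it is a factor of a system that is generated by its isotropy factors $\cI_1,\ldots,\cI_d$. An extension $X\to Y$ is a \textbf{$\Lambda$-group extension} if it is relatively ergodic for the group $\Lambda$ and has coordinates $X\cong Y\ltimes G_\bullet$ in which
\[\g(y,g)=(\g y,\rho(\g,y)g)\qquad(\g\in\Lambda).\]
Here $y\mapsto G_y$ is a $\Lambda$-invariant measurable family of compact metrizable groups, as in \cite{Aus}, and the fibres carry Haar measure.

\begin{thm}[Joint distributions of isotropy factors]\label{thm:iso}
Let $d\geq2$, let $\G_0,\ldots,\G_d$ have commuting actions on $X$, and put $\cV_i:=\cI_i\wedge\bigvee_{j\neq i}\cI_j$.
\begin{enumerate}
\item[(1)] The tuple $(\cV_i)_i$ is the smallest tuple of subfactors over which $(\cI_i)_i$ is relatively independent.
\item[(2)] The factor $\cV_0$ is a box system for $\G_1,\ldots,\G_d$. There is a tower of factors
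\[\cI_{01}\vee\cdots\vee\cI_{0d}=\cY_1\subseteq\cY_2\subseteq\cdots\subseteq\cY_d=\cV_0\]
in which $\cY_k$ is a $\G_k$-group extension of $\cY_{k-1}$. The same holds for each $\cV_i$.
\item[(3)] The joining $\bigvee_i\cV_i$ is reached from $\bigvee_{i<j}\cI_{ij}$ by a finite tower, with one step for each $e\subseteq\{0,\ldots,d\}$ of size at least $3$. For the action of $\G_e$, that step is a relatively ergodic extension by compact homogeneous space data.
\item[(4)] Every box system for $\G_1,\ldots,\G_d$ occurs as $\cV_0$ in some system with $\G_0=\bbZ$.
\end{enumerate}
\end{thm}

A tuple of factors $(\mc C_1,\ldots,\mc C_d)$ is \textbf{characteristic} if replacing each $f_i$ by $\E(f_i\,|\,\mc C_i)$ never changes the $L^2$-limit of \eqref{eq:av}.

\begin{thm}[Characteristic factors for nonconventional averages]\label{thm:char}
Let $T_1,\ldots,T_d$ be commuting invertible transformations, $d\geq2$, and put $T_0:=\id$. There is a smallest characteristic tuple $(\mc C_i)_i$. Each $\mc C_i$ is a box system for the $d$ transformations $T_iT_j^{-1}$, $j\neq i$. It is a tower of $d-1$ extensions of the join of their isotropy factors, each a group extension for one of these transformations. Conversely, every box $\bbZ^d$-system occurs as $\mc C_1$ in this way.
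\end{thm}

The proof also shows that Theorem~\ref{thm:iso} describes the Furstenberg self-joining of $T_1,\ldots,T_d$. By the converse statements, both of Austin's questions lead to exactly the class of box systems. Our main result describes this class by induction on $d$.

Let $\cZ_e$ be the largest factor that is a box system for $(\G_i)_{i\in e}$. This is Host's box factor, and $\cZ_{\{i\}}=\cI_i$. Let $X^{[e]}$ denote $X^{\{0,1\}^e}$ with Host's cubic measure, which is recalled in Section~\ref{sec:cubes}. Write $\G:=\G_{[d]}$ and $\hi:=[d]\setminus\{i\}$.

\begin{thm}[Structure of box systems]\label{thm:main}
Let $d\geq2$, let $X$ be a box system, and let $W$ be the factor given by $\cW:=\bigvee_i\cZ_\hi$.
\begin{enumerate}
\item[(1)] For each $i$, $X$ is a $\G_i$-group extension of $\cZ_\hi\vee\cI_i$ whose group data and cocycle are $\cZ_\hi$-measurable.
\item[(2)] The extension $X\to W$ is isometric for the whole action of $\G$.
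\item[(3)] If $d=2$, then $X\cong W\ltimes G_\bullet$ for some $\G$-invariant group data. Here $\G_1$ acts on the fibres from the left by an $\cI_2$-measurable cocycle, and $\G_2$ acts from the right by an $\cI_1$-measurable cocycle.
\item[(4)] If $d\geq3$, there are $\G$-invariant compact \emph{Abelian} group data $A_\bullet$ and, for each $i$, a coordinate $a_i:X\to A_\bullet$ that exhibits $X$ as a $\G_i$-group extension of $W$, with cocycle $\rho_i$ say. For $i\neq j$ we have
\[a_i=\Phi_{ij}a_j+c_{ij},\]
where $c_{ij}$ is $\cW$-measurable and $\Phi_{ij}$ is a $\cZ_{\{i,j\}}$-measurable automorphism of $A_\bullet$. For each $i$ there is a section $F:W^{[\hi]}\to A_\bullet$ such that, almost surely,
\begin{equation}\label{eq:type}
\sum_{\om\in\{0,1\}^\hi}(-1)^{|\om|}\,\Theta_\om(\bw)\,\rho_i(\g,w_\om)=F(\g\bw)-F(\bw)\qquad(\g\in\G_i).
\end{equation}
The $\Theta_\om$ are $\G_i$-invariant automorphisms of $A_\bullet$. They are determined by $\Theta_\bo=\id$ and the rule $\Theta_\om\Phi_{ij}(w_\om)=\Theta_{\om'}\Phi_{ij}(w_{\om'})$ for each edge $\om\om'$ in direction $j$.
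\end{enumerate}
Conversely, a system of the form in (3), with $\cW=\cI_1\vee\cI_2$, is a box system. Also, let $X\to W$ be an extension of $\G$-systems with $W$ any box system. Suppose that for one $i$ it is a $\G_i$-group extension by $\G$-invariant Abelian data, whose cocycle satisfies \eqref{eq:type} for some $F$ and some $\G_i$-invariant automorphisms $\Theta_\om$. Then $X$ is a box system.
\end{thm}

In an arbitrary system the theorem applies to each $\cZ_e$ with $|e|\geq2$, under the action of $\G_e$. Part (3), together with Theorem~\ref{thm:iso}, recovers Austin's theorem on three isotropy factors. Part (4) shows that no new non-Abelian groups appear with more than two directions.

\begin{cor}[Towers of optimal height]\label{cor:tower}
Let $X$ be a box system, and put
\[\cY_k:=\cZ_{[k]}\vee\bigvee_j\cI_j,\qquad \mc N_k:=\cZ_{[k]}\vee\bigvee_{i<j}\cZ_{\{i,j\}}.\]
For $2\leq k\leq d$, $\cY_k$ is a $\G_k$-group extension of $\cY_{k-1}$. For $3\leq k\leq d$, $\mc N_k$ is a $\G_k$-group extension of $\mc N_{k-1}$ whose fibre groups are nilpotent of class at most $k-2$.
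\end{cor}

The differences from the case $d=2$ cannot be avoided. We will see that $d-1$ steps may be needed, that the automorphisms $\Phi_{ij}$ cannot always be removed, and that $\cV_0$ can be a nontrivial relatively weakly mixing extension of $\cY_1$ for the whole action. We do not list the solutions of \eqref{eq:type} explicitly. Proposition~\ref{prop:transfer} shows that such a list, even for commuting transformations, would have to include the Host--Kra factors of all countable Abelian groups.

Several ideas below come from earlier work. We rely on the non-ergodic Mackey and Furstenberg--Zimmer theories of \cite{Aus}; see \cite{EJK} for a later generalization. The cubic measures and their basic properties are due to Host \cite{Host}. Equation \eqref{eq:type} is a twisted form of the `type' condition of Host and Kra, and our use of commutators of edge transformations is theirs \cite{HK}. Proposition~\ref{prop:veech} is a version of Veech's criterion \cite{Vee}. Part (2) rests on a form of the observation of Furstenberg and Katznelson \cite{FurKat} that compactness for commuting groups implies compactness for their product. The main new step is Lemma~\ref{lem:graph}, which produces the group structure without any symmetry between the directions.

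Section~\ref{sec:back} collects background, and Section~\ref{sec:cubes} treats cubes and box factors. Section~\ref{sec:struct} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:tower}. The two applications are in Section~\ref{sec:app}, the examples in Section~\ref{sec:ex}, and two open questions in Section~\ref{sec:ques}.

\section{Background and notation}\label{sec:back}

\subsection{Systems and factors}

All probability spaces are standard, and functions and $\sigma$-algebras are taken modulo null sets. A factor is an invariant $\sigma$-algebra such as $\cY$, and the Roman letter $Y$ denotes a system that realizes it. We write $X\times_YX$ for the relatively independent self-joining. A tuple $(\mc A_i)$ is relatively independent over subalgebras $(\mc B_i)$ if $\int\prod f_i=\int\prod\E(f_i\,|\,\mc B_i)$ for all $f_i\in L^\infty(\mc A_i)$.

Let a countable group $\Lambda$ act on $X$, with isotropy factor $\cI$. Choose a symmetric probability measure $p$ on $\Lambda$ with full support and $p(1)\geq1/2$, and set $Pf:=\sum_\g p(\g)f\circ\g$. Then $0\leq P\leq1$ on $L^2(\mu)$, and the fixed vectors of $P$ are the invariant functions. Hence $P^n$ decreases strongly to $\E(\cdot\,|\,\cI)$. For $\Lambda=\G_i$ we write $p_i$, $P_i$ and $\E_i$. The projections $\E_i$ commute with one another.

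\begin{lem}\label{lem:indep}
\begin{enumerate}
\item[(1)] Any $\Lambda$-invariant $\sigma$-algebra $\cY$ is relatively independent from $\cI$ over $\cY\wedge\cI$.
\item[(2)] Suppose that $\mc B,\mc D\subseteq\mc A$, and that $\mc A$ and $\mc C$ are relatively independent over $\mc B$. Then $\mc A\wedge(\mc D\vee\mc C)\subseteq\mc D\vee\mc B$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the operator $P$ preserves $L^2(\cY)$, and so does the limit of its powers. For (2), if $f\in L^\infty(\mc D)$ and $h\in L^\infty(\mc C)$, then $\E(fh\,|\,\mc A)=f\,\E(h\,|\,\mc B)$.
\end{proof}

\subsection{Measurable selectors}

We use two standard selection theorems. A Borel map between standard Borel spaces has a Borel section defined almost everywhere, for any measure carried by its image. A measurable family of nonempty compact sets has a countable family of measurable sections that is dense in every fibre.

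\begin{lem}\label{lem:select}
Let $U$ and $V$ be probability spaces with measure-preserving maps, both denoted $s$, to a space $S$. Let $(J,\lambda)$ have a map $(u,v):J\to U\times V$ that sends $\lambda$ to the relatively independent product over $S$. Let $J_0\subseteq J$ be Borel and conull. Then there are a measurable section $v_0:S\to V$ and a measurable map $j:U\to J_0$ with
\[u(j(t))=t,\qquad v(j(t))=v_0(s(t))\qquad\hbox{for almost every }t\in U.\]
\end{lem}

\begin{proof}
Disintegrate $\lambda$ over $v$. For almost every $v$, the measure $\lambda_v$ is carried by $J_0$ and by the fibre over $v$, and its image in $U$ is the conditional measure at $s(v)$. Select $v_0(s)$ among these points. The measure $\int_S\lambda_{v_0(s)}\,ds$ projects onto the measure of $U$, and is carried by the Borel set $\{j\in J_0:v(j)=v_0(s(u(j)))\}$. A second selection in this set gives $j$.
\end{proof}

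\subsection{Extensions by group data}

Compact group data $G_\bullet$ on $Y$ are a measurable family of closed subgroups $G_y$ of a fixed compact metrizable group. The space $Y\ltimes G_\bullet/H_\bullet$ is the union of the fibres $G_y/H_y$, with their Haar measures. An extension $X\to Y$ is \textbf{isometric} if $L^2(X)$ is spanned by invariant $L^\infty(Y)$-modules of finite rank. We need the following results from Austin's paper, cited by their numbers in the arXiv version.

\begin{thm}[Austin \cite{Aus}]\label{thm:austin}
Let $(Y,\nu)$ be a $\Lambda$-system. All group data below are $\Lambda$-invariant.
\begin{enumerate}
\item[(1)] (Theorems 5.9 and 5.12; Corollaries 3.8 and 4.9.) A relatively ergodic extension $X\to Y$ has a maximal isometric subextension $K$, which contains every subextension by homogeneous space data. It is a skew product $Y\ltimes G_\bullet/H_\bullet$ in which $H_\bullet$ contains no nontrivial normal subgroup of $G_\bullet$ and $Y\ltimes G_\bullet\to Y$ is relatively ergodic. Every invariant function on $X\times_YX$ factors through $K\times_YK$.
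\item[(2)] (Theorem 4.1.) For a skew product $Y\ltimes G_\bullet$ with cocycle $\rho$ there are data $M_\bullet\leq G_\bullet$ and a section $b$ such that $b(\g y)\rho(\g,y)b(y)^{-1}\in M_y$, and such that the isotropy factor is generated by that of $Y$ and the map $(y,g)\mapsto M_yb(y)g$.
\item[(3)] (Proposition 4.7.) Any invariant and relatively ergodic lift of $\nu$ to such a skew product is fibrewise the Haar measure on $b(y)^{-1}K_y$, for some section $b$ and data $K_\bullet\leq G_\bullet$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:base}
Inside a $\Lambda$-system with isotropy factor $\cI$, let $\cY'$ be a $\Lambda$-group extension of $\cY$, and let $\mc F\supseteq\cY\vee\cI$ be a factor. Then $\cY'\vee\mc F$ is a $\Lambda$-group extension of $\mc F$.
\end{lem}

\begin{proof}
This extension is a skew product that carries a relatively ergodic lift of the base measure. Apply Theorem~\ref{thm:austin}(3), and use the fibre coordinate $b(y)g\in K_y$.
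\end{proof}

\section{Cubes and box factors}\label{sec:cubes}

The results of this section are due to Host \cite{Host} for $\bbZ$-actions; for Abelian and amenable groups see also \cite{TZ,Gri}. We give proofs that work for all countable groups. Functions in this section are real-valued.

Let $X^{[i]}$ be $X^2$ with the measure $\mu\otimes_{\cI_i}\mu$ and the diagonal action of $\G$. Iterating this construction over $i\in e$ gives a system $X^{[e]}$ on $X^{\{0,1\}^e}$, whose measure we call $\mu_e$. By Lemma~\ref{lem:indep}(1), factor maps send cubic measures to cubic measures.

\begin{lem}\label{lem:order}
The measure $\mu_e$ does not depend on the order of the iteration.
\end{lem}

\begin{proof}
It suffices to treat $e=\{1,2\}$. Let $\lambda$ be obtained by doubling first in direction $1$, and $\lambda'$ by doubling first in direction $2$. Both are invariant under the two reflections of the square. For a finite sum $F=\sum_kf_k\otimes g_k$ of bounded functions and $\delta\in\G_2$, put $F_\delta:=\sum_kf_k\cdot(g_k\circ\delta)$. For every $n$,
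\begin{align*}
\int F(x_{00},x_{01})F(x_{10},x_{11})\,d\lambda
&=\lim_m\sum_\delta p_2^{*m}(\delta)\langle F_\delta,\E_1F_\delta\rangle\\
&\leq\lim_m\sum_\delta p_2^{*m}(\delta)\langle F_\delta,P_1^nF_\delta\rangle
=\langle F,P_1^nF\rangle_{L^2(X^{[2]})},
\end{align*}
where $X^{[2]}$ here means $X$ doubled in direction $2$. As $n\to\infty$, the right side tends to the same integral against $\lambda'$. Thus
\[D(f,g,f',g'):=\int f(x_{00})g(x_{01})f'(x_{10})g'(x_{11})\,d(\lambda'-\lambda)\]
is a positive semidefinite form in $f\otimes g$ and $f'\otimes g'$. Exchanging the directions shows that it is a negative semidefinite form in $f\otimes f'$ and $g\otimes g'$. So $D(f,f,f,f)=0$. The Cauchy--Schwarz inequality for the second form gives $D(f,g,f,g)=0$, and for the first form it then gives $D=0$.
\end{proof}

Consequently $X^{[e]}=(X^{[e\setminus i]})^{[i]}=(X^{[i]})^{[e\setminus i]}$ for each $i\in e$. The measure $\mu_e$ is invariant under reflections of the cube, and under the action of $\G_i$ on either face $\{\om_i=0\}$ or $\{\om_i=1\}$ alone. Applying Cauchy--Schwarz once in each direction gives
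\begin{equation}\label{eq:gcs}
\Big|\int\prod_\om h_\om(x_\om)\,d\mu_e\Big|^{2^{|e|}}\leq\prod_\om\int\prod_\eta h_\om(x_\eta)\,d\mu_e.
\end{equation}

Write $x_*:=(x_\om)_{\om\neq\bo}$. Define $\cZ_e=\cZ_e(X)$ to consist of the sets $B$ for which $1_B(x_\bo)$ agrees $\mu_e$-almost surely with a function of $x_*$. Parts (2) and (4) of the next lemma show that this agrees with the definition in the Introduction.

\begin{lem}\label{lem:box}
\begin{enumerate}
\item[(1)] Under $\mu_e$, $x_\bo$ and $x_*$ are relatively independent over $\cZ_e$, lifted through $x_\bo$. Hence all the coordinates are relatively independent over their copies of $\cZ_e$.
\item[(2)] If $\cY$ is $\G_e$-invariant and $h\in L^\infty(\cY)$, then $\E(h\,|\,\cZ_e(X))=\E(h\,|\,\cZ_e(Y))$. In particular $\cZ_e(Y)=\cY\wedge\cZ_e(X)$.
\item[(3)] We have $\cZ_{\{i\}}=\cI_i$, and $\cZ_e$ increases with $e$. It is preserved by $\G$ and by every automorphism that commutes with $\G_e$.
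\item[(4)] We have $\cZ_e=\cX$ if and only if $X$ is a box system for $(\G_i)_{i\in e}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let each $\G_i$ act on the face $\{\om_i=1\}$. A function that is invariant for $\G_i$ depends only on the opposite face. By induction on $|e|$, the isotropy factor of the joint action is $\sigma(x_\bo)$. Now apply Lemma~\ref{lem:indep}(1) to the factor $\sigma(x_*)$. The second assertion follows by reflection.

(2) Clearly $\cZ_e(Y)\subseteq\cZ_e(X)$. If $\E(h\,|\,\cZ_e(Y))=0$, then $\int\prod_\om h(x_\om)\,d\mu_e=0$ by (1) applied in $Y$. By \eqref{eq:gcs}, $h(x_\bo)$ is then orthogonal to all functions of $x_*$, so $h$ is orthogonal to $L^2(\cZ_e(X))$.

(3) This is immediate from the definition, since the faces of $X^{[e]}$ carry cubic measures.

(4) A system generated by the $\cI_i$, $i\in e$, has $\cZ_e=\cX$ by (3), and so do its factors by (2). Conversely, suppose that $\cZ_e=\cX$, and let each $\G_i$ act on the face $\{\om_i=0\}$ of $X^{[e]}$. Then $x_\bo$ is a factor map onto $X$. This system is generated by $x_*$, and each coordinate of $x_*$ is invariant under some $\G_i$.
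\end{proof}

\section{The structure theorem}\label{sec:struct}

\subsection{A criterion for group extensions}

\begin{prop}\label{prop:veech}
Let $X$ be a $\Lambda$-system with isotropy factor $\cI$, and let $\cZ$ be a factor. Let $\mc J$ be the isotropy factor of $X\times_ZX$, whose points we write as $(x,x')$. Suppose that
\begin{equation}\label{eq:graph}
\sigma(x')\subseteq\sigma(x)\vee\mc J.
\end{equation}
Then $X$ is a $\Lambda$-group extension of $\cZ\vee\cI$, with $\cZ$-measurable group data and cocycle.
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $U$, $S$ and $J$ be the spaces of ergodic components of $X$, $Z$ and $X\times_ZX$. Denote the components of $X$ by $\mu_u$, and those of $X\times_ZX$ by $\lambda_j$. The two coordinates induce maps $u,u':J\to U$. Since $\cI$ and $\cZ$ are relatively independent over $S$, the law of $(u,u')$ is that of $U\times_SU$.

By \eqref{eq:graph} and symmetry, there are Borel maps $\phi,\phi'$ with $x'=\phi(x,j)$ and $x=\phi'(x',j)$ almost surely. Hence for $j$ in a conull Borel set $J_0$, the map $\phi(\cdot,j)$ is an isomorphism of $\Lambda$-systems $(X,\mu_{u(j)})\to(X,\mu_{u'(j)})$ that preserves the image in $Z$.

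Choose $v_0:S\to U$ and $j:U\to J_0$ by Lemma~\ref{lem:select}. Let $Y$ be the direct integral over $s\in S$ of the systems $(X,\mu_{v_0(s)})$. Applying $\phi(\cdot,j(u))$ on each component gives an isomorphism $X\cong U\times_SY$. Thus $Y$ is a $\Lambda$-factor of $X$ that contains $Z$ and has isotropy factor $S$. It remains to show that $Y\to Z$ is a $\Lambda$-group extension.

\textbf{Step 2.} Since $\cX=\cY\vee\cI$, hypothesis \eqref{eq:graph} gives $\sigma(y')\subseteq\sigma(y)\vee\mc J$. By Lemma~\ref{lem:indep} we may replace $\mc J$ here by the isotropy factor of $Y\times_ZY$. Let $K$ be the maximal isometric subextension of $Y\to Z$. By Theorem~\ref{thm:austin}(1), $y'$ is a function of $y$ and the image of $y'$ in $K$. As $y$ and $y'$ are relatively independent over $Z$, Lemma~\ref{lem:indep}(2) gives $Y=K$.

So $Y=Z\ltimes G_\bullet/H_\bullet$ as in Theorem~\ref{thm:austin}(1). Because $Z\ltimes G_\bullet$ is relatively ergodic, the invariant functions on its relative square are the functions of $(s,g^{-1}g')$. The invariant functions on $Y\times_ZY$ are therefore the functions of $(s,Hg^{-1}g'H)$. It follows that $g'H$ is almost surely determined by $z$, $gH$ and $Hg^{-1}g'H$.

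For $h\in H$, replacing $g'$ by $ghg^{-1}g'$ preserves both the measure and these three data. Hence $k^{-1}hk\in H$ for almost all $(k,h)\in G\times H$, and so for all of them by continuity. Thus $H_\bullet$ is normal, and therefore trivial.
\end{proof}

\subsection{One direction at a time}

\begin{lem}\label{lem:graph}
If $X$ is a box system and $d\geq2$, then \eqref{eq:graph} holds for $\Lambda=\G_i$ and $\cZ=\cZ_\hi$.
\end{lem}

\begin{proof}
Write points of $X^{[i]}$ as $(x_0,x_1)$, and let $\cZ':=\cZ_\hi(X^{[i]})$. View the full cube as $(X^{[i]})^{[\hi]}$, so that its coordinates are the edges in direction $i$. By Lemma~\ref{lem:box}(4), the end $x_1$ of the edge at the origin is a function of $x_0$ and the other edges. By Lemma~\ref{lem:box}(1), this edge is relatively independent from the other edges over $\cZ'$. Lemma~\ref{lem:indep}(2) now gives
\begin{equation}\label{eq:edge}
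\sigma(x_1)\subseteq\sigma(x_0)\vee\cZ'.
\end{equation}

Let $\lambda$ be the relatively independent self-joining of $X^{[i]}$ over $\cZ'$, with coordinates $(x_0,x_1,x_0',x_1')$. By Lemma~\ref{lem:box}(2), the pair $(x_1,x_1')$ has the law of $X\times_ZX$.

For $\g\in\G_i$, the automorphism $\id\times\g$ of $X^{[i]}$ commutes with $\G_\hi$, so it preserves $\cZ'$. Hence $\lambda$ is preserved when $\G_i$ acts on $x_1$ and $x_1'$ and fixes $x_0$ and $x_0'$. Let $\mc J'$ be the isotropy factor of this action. By \eqref{eq:edge} for the second copy,
\[\sigma(x_1')\subseteq\sigma(x_0')\vee\cZ'\subseteq\sigma(x_0',x_0,x_1)\subseteq\sigma(x_1)\vee\mc J'.\]
By Lemma~\ref{lem:indep}, applied to the factor $\sigma(x_1,x_1')$, we may replace $\mc J'$ by $\mc J'\wedge\sigma(x_1,x_1')$. This is \eqref{eq:graph}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1)--(3)]
Part (1) follows from Lemma~\ref{lem:graph} and Proposition~\ref{prop:veech}. Since $\cW\supseteq\cZ_\hi\vee\cI_i$, Lemma~\ref{lem:base} then shows that $X\to W$ is a $\G_i$-group extension for every $i$.

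For (2), regard $L\in L^2(X\times_WX)$ as a family of Hilbert--Schmidt operators $L_w$ on the fibres over $W$. Call $L$ positive if almost all $L_w$ are positive semidefinite. The positive kernels form a closed, convex, $\G$-invariant cone, so each $\E_i$ preserves positivity.

Fix $i$. Take an increasing sequence of $\G_i$-invariant finite-rank modules with dense union, and let $\Pi_n$ be the kernels of the fibrewise projections onto them. These kernels are $\G_i$-invariant. If $L$ is positive and nonzero, then for large $n$
\[\langle\E_iL,\Pi_n\rangle=\langle L,\Pi_n\rangle=\int\mathrm{tr}(L_w\Pi_{n,w})\,dw>0.\]
Hence $\E_1\cdots\E_d(h\otimes\bar h)\neq0$ for every nonzero bounded $h$. The operator $\E_1\cdots\E_d$ is the projection onto the $\G$-invariant functions. By Theorem~\ref{thm:austin}(1), no such $h$ is orthogonal to the maximal $\G$-isometric subextension of $X\to W$. That subextension is therefore $X$.

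For (3), take the coordinate $g$ given by (1) with $i=1$. Its group data are $\cI_{12}$-measurable and its $\G_1$-cocycle is $\cI_2$-measurable. So for $\delta\in\G_2$ the function $g(x)^{-1}g(\delta x)$ is $\G_1$-invariant. This says that $\G_2$ acts from the right by an $\cI_1$-measurable cocycle.
\end{proof}

\subsection{Comparing the directions}

For $i\in e$ and $|e|\geq2$, let $\mc R_{i,e}$ be the group of automorphisms of $(X,\mu)$ that commute with $\G_i$ and fix every $\cZ_{e\setminus i}$-measurable function.

\begin{lem}\label{lem:edges}
\begin{enumerate}
\item[(1)] If $R\in\mc R_{i,e}$, then applying $R$ at both ends of one edge in direction $i$ preserves $\mu_e$. Moreover $R$ preserves the $\sigma$-algebra $\cZ_e$.
\item[(2)] If $\cZ_e=\cX$ and $i\neq j$, then $\mc R_{i,e}$ commutes with $\mc R_{j,e}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma~\ref{lem:box}(1), applying $R$ at a single vertex preserves $\mu_{e\setminus i}$. This automorphism of $X^{[e\setminus i]}$ commutes with $\G_i$, so applying it to both halves of $(X^{[e\setminus i]})^{[i]}$ preserves $\mu_e$. Composing over all edges in direction $i$, we may apply $R$ at every vertex. Hence $R$ preserves $\cZ_e$.

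(2) Apply $R\in\mc R_{i,e}$ and $R'\in\mc R_{j,e}$ along the edges at $\bo$ in directions $i$ and $j$. The commutator of these two maps preserves $\mu_e$, acts on $x_\bo$ by $[R,R']$, and fixes $x_*$. Since $x_*$ determines $x_\bo$, we get $[R,R']=\id$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (4)]
For each $i$, choose a coordinate $g_i:X\to G^i_\bullet$ that exhibits $X$ as a $\G_i$-group extension of $W$. If $h$ is an $\cI_i$-measurable section of $G^i_\bullet$, let $R^i_h$ be right translation by $h$ in this coordinate. Then $R^i_h\in\mc R_{i,[d]}$.

\textbf{Step 1: the groups are Abelian.} Let $\mu_w$ be the conditional measures over $W$. Let $\mathsf L^i_w$ and $\mathsf R^i_w$ be the compact groups of automorphisms of $(X,\mu_w)$ given by left and right translations in the coordinate $g_i$. Apply Lemma~\ref{lem:edges}(2) to countable dense families of sections. It follows that for almost every $w$, the groups $\mathsf R^i_w$ and $\mathsf R^j_w$ commute whenever $i\neq j$.

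A measure-preserving map of a compact group that commutes with all right translations is almost everywhere a left translation. So $\mathsf R^j_w$ is a closed subgroup of $\mathsf L^i_w$. It acts ergodically, and hence $\mathsf R^j_w=\mathsf L^i_w$. Since $d\geq3$, we can choose $k\notin\{i,j\}$. Then $\mathsf R^j_w=\mathsf L^i_w=\mathsf R^k_w$, while $\mathsf R^j_w$ commutes with $\mathsf R^k_w$. All of these groups are therefore Abelian and equal.

The change of coordinates $g_i\circ g_j^{-1}$ conjugates translations to translations. So on almost every fibre it is a continuous isomorphism $G^j_w\to G^i_w$ followed by a translation. Its graph is the support of the law of $(g_j,g_i)$ under $\mu_w$, and hence depends measurably on $w$.

\textbf{Step 2: the group data can be made invariant.} We show by induction on $k$ that all the $G^i_\bullet$ are measurably isomorphic to some $\cI_{[k]}$-measurable data. For $k=1$ take $G^1_\bullet$. Suppose that $A'_\bullet$ serves for $k$. The factors $\cI_{[k]}$ and $\cI_{k+1}$ are relatively independent over $\cI_{[k+1]}$. Apply Lemma~\ref{lem:select} with $J=W$, with $U,V,S$ realizing these three factors, and with $J_0$ the domain of a Borel family of isomorphisms $A'_\bullet\to G^{k+1}_\bullet$. We obtain isomorphisms $A'_t\to G^{k+1}_{v_0(s(t))}$ whose targets are $\cI_{[k+1]}$-measurable.

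At $k=d$ we reach $\G$-invariant data $A_\bullet$. Both $G^i_\bullet$ and $A_\bullet$ are $\cI_i$-measurable, so one more selection makes the isomorphism between them $\cI_i$-measurable. Composing $g_i$ with it gives $a_i$, and $\G_i$ still acts by translations. By Step 1, $a_i=\Phi_{ij}a_j+c_{ij}$ with $\cW$-measurable coefficients. From now on we regard $R^j_h$ as translation by $h$ in the coordinate $a_j$. In the coordinate $a_i$ it is translation by $\Phi_{ij}h$.

\textbf{Step 3: the cocycle equation.} Fix $i$, and put $\Omega:=\{0,1\}^\hi$. Since $\cZ_\hi\subseteq\cW$, Lemma~\ref{lem:box}(1) identifies $X^{[\hi]}$ with $W^{[\hi]}\ltimes A_\bullet^\Omega$, using $a_i$ at each vertex. The group $A_\bullet$ is the same at all vertices because it is $\G$-invariant. The cocycle of $\G_i$ is $(\rho_i(\g,w_\om))_\om$. Let $M_\bullet\leq A_\bullet^\Omega$ and $b$ be given for it by Theorem~\ref{thm:austin}(2).

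Consider translation of $X^{[\hi]}$ by a section $t(\bw)$ of $A_\bullet^\Omega$. Applying this to one half of $(X^{[\hi]})^{[i]}$ preserves $\mu_{[d]}$ if and only if it fixes every $\G_i$-invariant function. This happens if and only if $t\in M_\bullet$ almost surely. We draw two conclusions.

First, $M_\bullet$ contains no nonzero element supported at one vertex, because each vertex of the full cube is determined by the others. So the maps $\iota_\om:A_\bullet\to A_\bullet^\Omega/M_\bullet$ induced by the coordinate inclusions are injective.

Second, let $\om\om'$ be an edge of $\Omega$ in direction $j$. An $\cI_j$-measurable section $h$ takes the same value at both ends of this edge. Lemma~\ref{lem:edges}(1), applied to $R^j_h$ for a dense family of $h$, gives
\[\iota_\om\Phi_{ij}(w_\om)+\iota_{\om'}\Phi_{ij}(w_{\om'})=0.\]

All the $\iota_\om$ therefore have the same image. Their images generate $A_\bullet^\Omega/M_\bullet$, so they are isomorphisms. Put $\Theta_\om:=(-1)^{|\om|}\iota_\bo^{-1}\iota_\om$. These automorphisms are $\G_i$-invariant because $M_\bullet$ is, and they obey the stated rule along edges. The homomorphism
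\[\Sigma(\ba):=\sum_\om(-1)^{|\om|}\Theta_\om a_\om\]
has kernel $M_\bullet$. Applying it to $b(\g\bw)+(\rho_i(\g,w_\om))_\om-b(\bw)\in M_\bw$ gives \eqref{eq:type} with $F:=-\Sigma(b)$.

Finally, take the edge at $\bo$ in direction $j$. We find that $\Phi_{ij}(x)\Phi_{ij}(x')^{-1}$ is a $\G_i$-invariant function on $X^{[j]}$. Under $\mu_{\{i,j\}}$, the value of $\Phi_{ij}$ at one vertex is thus determined by its values at the other three. So $\Phi_{ij}$ is $\cZ_{\{i,j\}}$-measurable.
\end{proof}

\begin{proof}[Proof of the converse in Theorem~\ref{thm:main}]
Take a system as in (3). Form the $G_\bullet$-extensions of $\cI_2$ and of $\cI_1$ by the two cocycles, both written as left cocycles, and join them relatively independently over $\cI_{12}$. This joining is generated by its two isotropy factors, and $(g,g')\mapsto gg'^{-1}$ maps it onto the given system.

Now suppose that \eqref{eq:type} holds, and let $a$ be the fibre coordinate. The function
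\[\sum_\om(-1)^{|\om|}\Theta_\om(\bw)a(x_\om)-F(\bw)\]
on $X^{[\hi]}$ is $\G_i$-invariant. Under $\mu_{[d]}$ it therefore takes the same value on the two faces $\{\om_i=0\}$ and $\{\om_i=1\}$. Since $W$ is a box system, $w_\bo$ is a function of $x_*$. This identity then expresses $a(x_\bo)$ as a function of $x_*$ too, so $\cZ_{[d]}=\cX$.
\end{proof}

\subsection{The towers}

\begin{proof}[Proof of Corollary~\ref{cor:tower}]
Apply Theorem~\ref{thm:main}(1) to $\cZ_{[k]}$ with $i=k$. Both $\cY_{k-1}$ and $\mc N_{k-1}$ contain $\cZ_{[k-1]}\vee\cI_k$, so Lemma~\ref{lem:base} gives the group extensions.

Let $G_\bullet$ be the group data of $\mc N_k$ over $\mc N_{k-1}$, and let $\mc G$ be the group of its $\cI_k$-measurable sections. This group acts faithfully on $\mc N_k$ by right translations, which commute with $\G_k$ and fix $\mc N_{k-1}$ pointwise. By Lemma~\ref{lem:edges}(1), they preserve $\cZ_e$ for every $e\subseteq[k]$. Let $\mc G_r$ consist of those that fix $\cZ_e$ pointwise whenever $e\subseteq[k]$ and $|e|\leq r$. Then $\mc G_2=\mc G$ and $\mc G_k$ is trivial. We claim that $[\mc G,\mc G_{r-1}]\subseteq\mc G_r$ for $r\geq3$.

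Let $R\in\mc G$ and $R'\in\mc G_{r-1}$, and take $e\subseteq[k]$ with $|e|=r$. We may assume that $k\in e$, since otherwise $\mc G$ fixes $\cZ_e$. Work on $Z_e$, with the base $\cW$ and the coordinates of Theorem~\ref{thm:main}(4), and choose $j\in e\setminus\{k\}$.

By Lemma~\ref{lem:edges}(2), $R$ commutes with each $R^j_h$. The latter is translation of $a_k$ by $\Phi_{kj}h$, and $R$ fixes this section because it is $\cZ_{\{j,k\}}$-measurable. Hence $a_k\circ R-a_k$ is invariant under all $R^j_h$. It is therefore $\cW$-measurable, and so is fixed by $R'$. On the other hand, $R'$ fixes $\cW$ and commutes with $\G_k$. So $a_k\circ R'-a_k$ is $\G_k$-invariant, and is fixed by $R$. It follows that $RR'$ and $R'R$ agree on $a_k$. They also agree on $\cW$, which $R$ preserves. This proves the claim.

Thus $\mc G$ is nilpotent of class at most $k-2$. Using a countable dense family of sections, the same holds for almost every fibre of $G_\bullet$.
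\end{proof}

\section{Applications}\label{sec:app}

\subsection{Application to joint distributions of isotropy factors}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
(1) By Lemma~\ref{lem:indep}(1), $\cI_i$ and $\bigvee_{j\neq i}\cI_j$ are relatively independent over $\cV_i$. So in $\int\prod f_i$ we may replace the functions $f_i\in L^\infty(\cI_i)$ by $\E(f_i\,|\,\cV_i)$ one at a time. Suppose that another tuple $(\mc B_i)$ has this property. Any $f\in L^\infty(\cI_i)$ with $\E(f\,|\,\mc B_i)=0$ is then orthogonal to $L^2(\bigvee_{j\neq i}\cI_j)$, and hence to $L^2(\cV_i)$. So $\cV_i\subseteq\mc B_i$.

(2) The factor $\cV_0$ lies in $\cI_1\vee\cdots\vee\cI_d$, so it is a box system. Its own isotropy factors are $\cV_0\wedge\cI_j=\cI_{0j}$. Now apply Corollary~\ref{cor:tower}.

(3) For $|e|\geq3$ put $\mc L_e:=\bigvee_{i\in e}\cZ_{e\setminus i}(V_i)$. Starting from $\bigvee_{i<j}\cI_{ij}$, adjoin the $\mc L_e$ one at a time, in non-decreasing order of $|e|$. The last factor obtained is $\bigvee_i\cV_i$.

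Let $\mc F$ be the factor reached just before $\mc L_e$ is adjoined. It contains $\cZ_{e\setminus\{i,j\}}(V_i)$ for all distinct $i,j\in e$. By Theorem~\ref{thm:main}(2), $\cZ_{e\setminus i}(V_i)$ is $\G_{e\setminus i}$-isometric over the join of these as $j$ varies. It is then $\G_e$-isometric, because $\G_i$ acts trivially on $V_i$. Hence $\mc F\vee\mc L_e$ is $\G_e$-isometric over $\mc F$. It is relatively ergodic because $\mc F\supseteq\cI_e$, so Theorem~\ref{thm:austin}(1) applies.

(4) Let $Y$ be a factor of a system $\tilde Y$ that is generated by its isotropy factors. Let $X$ be the joining of countably many copies of $\tilde Y$, indexed by $\bbZ$, that is relatively independent over $Y$. Let $\G$ act diagonally, and let $\G_0=\bbZ$ shift the copies. The fibres over $Y$ are Bernoulli shifts, so $\cI_0=\cY$. Also $\cI_1\vee\cdots\vee\cI_d=\cX$. Hence $\cV_0=\cY$.
\end{proof}

\subsection{Application to characteristic factors}

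The averages \eqref{eq:av} converge in $L^2$ by Tao's theorem \cite{Tao}. They converge to the same limit along any sequence of intervals whose lengths tend to infinity \cite{AusConv}, \cite[Theorem 1]{Host}. The \textbf{Furstenberg self-joining} $\mu^{\mathrm F}$ on $X^{d+1}$ is defined by
\[\int\prod_{j=0}^df_j(x_j)\,d\mu^{\mathrm F}=\lim_N\frac1N\sum_{n=1}^N\int\prod_{j=0}^df_j\circ T_j^n\,d\mu.\]
It is invariant under the commuting transformations $S_i:=T_0T_i^{-1}\times\cdots\times T_dT_i^{-1}$, for $0\leq i\leq d$.

\begin{lem}\label{lem:furst}
The isotropy factor of $S_i$ is $\sigma(x_i)$.
\end{lem}

\begin{proof}
Clearly $S_i$ fixes $x_i$. Let $F:=\prod_jf_j(x_j)$ and $u_n:=\prod_jf_j\circ(T_jT_i^{-1})^n$, and let $u$ be the limit of the averages of $u_n$. Expanding the square gives
\[\Big\|\frac1H\sum_{h=1}^HF\circ S_i^h-u(x_i)\Big\|^2_{L^2(\mu^{\mathrm F})}=\lim_N\frac1N\sum_{n=1}^N\Big\|\frac1H\sum_{h=1}^Hu_{n+h}-u\Big\|^2_{L^2(\mu)}.\]
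The right side tends to $0$ as $H\to\infty$, by convergence along arbitrary intervals. So $F$ projects to $u(x_i)$ on the isotropy factor of $S_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
The limit of \eqref{eq:av} is determined by its integrals against functions $f_0$. So $(\mc C_1,\ldots,\mc C_d)$ is characteristic if and only if the coordinates of $\mu^{\mathrm F}$ are relatively independent over $(\cX,\mc C_1,\ldots,\mc C_d)$. By Lemma~\ref{lem:furst} and Theorem~\ref{thm:iso}(1), the smallest such tuple is $\mc C_i=\cV_i$, computed for $S_0,\ldots,S_d$. On the coordinate $x_i$, the map $S_j$ acts as $T_iT_j^{-1}$. The description of $\mc C_i$ is now Theorem~\ref{thm:iso}(2).

For the converse, let $(Y,R_1,\ldots,R_d)$ be a box system. Take $X$ from the proof of Theorem~\ref{thm:iso}(4), with shift $S$ and diagonal transformations $R_j$. Put
\[D_j:=SR_j,\qquad T_1:=D_1,\qquad T_j:=D_1D_j^{-1}\quad(j\geq2).\]
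The transformations $T_1T_j^{-1}$, $j\neq1$, are then $D_1,\ldots,D_d$, and they restrict to $R_1,\ldots,R_d$ on $Y$. By Lemma~\ref{lem:indep}(1) and the proof of Lemma~\ref{lem:furst}, $L^2(\mc C_1)$ is spanned by the limits of
\[\frac1N\sum_{n=1}^N\prod_{j=1}^db_j\circ D_j^{-n},\qquad b_j\in L^\infty(X).\]
If $f$ and the $b_j$ depend on finitely many copies of $\tilde Y$, then for large $n$ this product is relatively independent from $f$ over $Y$. By approximation, all these limits are $\cY$-measurable. If instead each $b_j$ is $R_j$-invariant, the limit is $\E(\prod_jb_j\,|\,\cY)$. Such products span $L^2(X)$, so $\mc C_1=\cY$.
\end{proof}

\section{Examples}\label{sec:ex}

By Theorems~\ref{thm:iso} and~\ref{thm:char}, each box system below occurs both as an obstruction to the independence of isotropy factors and as a minimal characteristic factor.

\begin{ex}[The height $d-1$ is needed]
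Let $T_1,\ldots,T_d$ all equal the classical skew product
\[T(t_1,\ldots,t_{d-1})=(t_1+\alpha,t_2+t_1,\ldots,t_{d-1}+t_{d-2})\]
on $\bbT^{d-1}$, with $\alpha$ irrational. The isotropy factors are trivial. Orbits are polynomial sequences of degree at most $d-1$, so $\sum_\om(-1)^{|\om|}x_\om=0$ under $\mu_{[d]}$. Hence this is a box system.

Let $X_m$ be the factor given by the first $m$ coordinates, and let $\chi$ be a character that involves a coordinate beyond $m+1$. The translates of $\chi\otimes\bar\chi$ on $X\times_{X_m}X$ are mutually orthogonal. So $\chi\otimes\bar\chi$ is orthogonal to the projection kernel of every invariant finite-rank module over $X_m$, and $\chi$ is orthogonal to the module. The maximal isometric extension of $X_m$ is therefore $X_{m+1}$. No tower of fewer than $d-1$ isometric extensions of the trivial factor reaches $X$.
\end{ex}

\begin{ex}[The automorphisms cannot be removed]
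Let $d=3$, $A:=\bbZ/3\bbZ$ and $H:=A\rtimes\{\pm1\}$. Let $Y_i$ be the Bernoulli shift $H^{\bbZ^3/\bbZ\mathbf e_i}$, on which $T_i$ is trivial, and put $\tilde X:=Y_1\times Y_2\times Y_3$. The group $H^3$ acts freely on $\tilde X$ by right multiplication, and commutes with the shifts. Define
\[K^*:=\{((a_i,\epsilon))_{i=1}^3:\ a_i\in A,\ \epsilon=\pm1\},\]
and let $K\leq K^*$ be the subgroup on which $a_1+a_2+a_3=0$. Then $X:=\tilde X/K$ is a box system.

Let $\{i,j,k\}=[3]$. In $\tilde X^{[\{i,j\}]}$, the four copies of $Y_k$ are independent of each other and of the remaining coordinates. Hence $\cZ_{\{i,j\}}(\tilde X)=\cY_i\vee\cY_j$. By Lemma~\ref{lem:box}(2), $\cZ_{\{i,j\}}(X)$ consists of the $K$-invariant sets in $\cY_i\vee\cY_j$. Now $K$ and $K^*$ have the same projection to each pair of coordinates, and $K^*$ is the largest subgroup with these projections. Hence $W=\tilde X/K^*$, and the fibres of $X\to W$ have three points.

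The ergodic components of $X\times_WX$ correspond to the double cosets $K\backslash K^*/K$, of which there are two. If there were one coordinate $a$ in which $T_1$, $T_2$ and $T_3$ all acted by translations, then $a-a'$ would be an invariant function with three values. So no such coordinate exists.
\end{ex}

\begin{ex}[The group must change along the tower]
Let $\alpha$ be a mixing automorphism of $A:=\bbT^2$. On $A^\bbZ\times A^\bbZ$, let $T_1$ shift the second factor, let $T_2$ shift the first, and let $T_3$ apply $\alpha$ to every coordinate. Let $X$ be the quotient by the group of pairs of equal constant sequences. This is a box system, and $\cI_3$ is trivial.

The factor $\cY_1=\cI_1\vee\cI_2$ is the further quotient by all pairs of constant sequences. Thus $X\times_{Y_1}X\cong X\times A$, and $T_3$ acts on this as the ergodic map $T_3\times\alpha$. So $X\to Y_1$ is nontrivial and relatively weakly mixing for the $\bbZ^3$-action, although it is a group extension for $T_1$ and for $T_2$.
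\end{ex}

Finally, the case of commuting transformations already contains the case of general groups.

\begin{prop}\label{prop:transfer}
Let $d\geq2$, and let $Y$ be a $\G$-system for any countable groups $\G_1,\ldots,\G_d$. There is a $\bbZ^d$-system on a product space $X=B\times Y$ such that
\[\bigvee_i\cI_i(X)=\mc B\otimes\bigvee_i\cI_i(Y),\qquad\cZ_e(X)=\mc B\otimes\cZ_e(Y)\quad\hbox{for }|e|\geq2.\]
\end{prop}

\begin{proof}
Let $B_i:=(\G_i^\bbZ,p_i^{\otimes\bbZ})$ and $B:=\prod_iB_i$. Let $T_i$ shift the sequence $b_i\in B_i$, fix the other $b_j$, and send $y$ to $b_{i,0}y$. These maps commute. Kakutani's random ergodic theorem \cite{Kak} states that the invariant functions of such a skew product do not depend on $b_i$, and are $\G_i$-invariant in the other variables. So $\cI_i(X)=\cI_i(B)\otimes\cI_i(Y)$, where $\cI_i(B)$ is generated by the $b_j$ with $j\neq i$. This gives the first formula.

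We claim that $X^{[e]}=B^{[e]}\times Y^{[e]}$ for all $e$. If this holds for $e$, and $i\notin e$, then $b_i$ is the same at all vertices. So $T_i$ acts on $X^{[e]}$ as a skew product of the same kind. Its isotropy factor is then $\cI_i(B^{[e]})\otimes\cI_i(Y^{[e]})$, which gives the claim for $e\cup\{i\}$. It follows that $\cZ_e(X)=\cZ_e(B)\otimes\cZ_e(Y)$, and $\cZ_e(B)=\mc B$ when $|e|\geq2$.
\end{proof}

For instance, let all the $\G_i$ be the same countable Abelian group, with the same ergodic action on $Y$. The fibre of $\cZ_{[d]}(X)$ over the join of the isotropy factors is then the Host--Kra factor of $Y$ of order $d-1$. The finer structure of such factors is still being worked out; see \cite{JST}.

\section{Further questions}\label{sec:ques}

When $d=2$, the proof of the converse in Theorem~\ref{thm:main} covers a box system by a joining of compact group extensions of its isotropy factors. For larger $d$, the cover $X^{[d]}$ used in Lemma~\ref{lem:box} is usually much bigger.

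\begin{ques}
Is every box $\bbZ^d$-system a factor of a joining of systems $\tilde X_1,\ldots,\tilde X_d$, where $T_i$ is trivial on $\tilde X_i$, and $\tilde X_i$ is a finite tower over $\cI_i$ in which each step is a group extension for some $T_j$?
\end{ques}

Corollary~\ref{cor:tower} passes from $\bigvee_{i<j}\cZ_{\{i,j\}}$ to $X$ in $d-2$ nilpotent steps. Adjoining the factors $\cZ_e$ one at a time gives Abelian steps instead, but more of them.

\begin{ques}
Can this be done in $d-2$ steps, each an extension by compact Abelian group data on which $\G$ acts by affine maps?
\end{ques}

\end{document}
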